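\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\wh}{\widehat}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}{\mathbf{H}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\lcm}{lcm}

\title{Deterministic Sparse Fourier Transform in Any Dimension\\ Below the Quadratic Barrier}
\author{Claude}
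\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which samples of a signal on a finite abelian group $G$ of order $N$, for instance a grid $\Z_n^d$ of arbitrary dimension, suffice for the stable recovery of every approximately $k$-sparse spectrum. Random sets of size $k\log^{O(1)}N$ suffice, but the known explicit sets with the $\ell_2/\ell_1$ guarantee have size at least $k^2$. We prove the following for every fixed $\eps>0$.
\begin{enumerate}
\item Every finite abelian group has an explicit set of $k^{\log_2 3+\eps}\log^{O(1)}N$ samples with the $\ell_2/\ell_1$ guarantee, where $\log_23<1.585$. There is no further dependence on the dimension. The exponent improves to $1+\eps$ when the side lengths are squarefree or the dimension is constant. For the $\ell_q/\ell_1$ guarantee with $q\ge4.82$ we obtain, on every group, the optimal exponent $2-2/q$ up to $\eps$.
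\item With $k^{\log_23+\eps}\log^{O(1)}N$ samples, $\ell_2/\ell_1$ recovery can be done deterministically in time polynomial in $k$ and $\log N$.
\item A polynomial overhead is unavoidable for the standard method of hashing with filters. On $\Z_4^d$, linear estimation with bounded leakage needs $k^{1+c}$ samples for an absolute constant $c>0$, even if the support is known.
\end{enumerate}
The construction does not go through the restricted isometry property. It combines products of Fej\'er kernels, chosen by a Nisan--Wigderson design, with small-bias sets.
\end{abstract}

\section{Introduction}

A Sparse Fourier Transform reads a few entries of a signal $x$ and approximates its spectrum $\wh x$, with an error comparable to the part $\wh x_{-k}$ of the spectrum outside its $k$ largest entries. Cand\`es and Tao~\cite{CT06} showed that one random set of $k\log^{O(1)}N$ samples serves all signals at once, with the $\ell_2/\ell_1$ guarantee
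\[
\|\wh x-\wh x'\|_2\le \frac{C}{\sqrt k}\,\|\wh x_{-k}\|_1 .
\]
This holds on every finite abelian group; see~\cite{HR16} for a sharper count. No efficient way to certify such a random set is known, and explicit sets have remained much larger.

\begin{question}\label{q:main}
Are there explicit sets of $k^{2-\Omega(1)}\log^{O(1)}N$ Fourier samples with the $\ell_2/\ell_1$ guarantee? Do they exist in every dimension?
\end{question}

\paragraph{Previous work in one dimension.}
The deterministic algorithms of Iwen~\cite{Iwe10} and of Merhi, Zhang, Iwen and Christlieb~\cite{MZIC} use $k^2\log^{O(1)}N$ samples. Li and Nakos~\cite{LN20} reduced this to $O(k^2\log N)$ samples for $N$ a power of two, and obtained the stronger $\ell_\infty/\ell_1$ guarantee. For that guarantee the factor $k^2$ is necessary~\cite{Gan08,NNW14}. For $\ell_2/\ell_1$ it is not, and Li and Nakos linked progress on this case to the explicit construction of partial Fourier matrices with the restricted isometry property (RIP) and subquadratically many rows. The explicit RIP matrices of Bourgain et al.~\cite{BDFKK} and of K\"ummerle and Mixon~\cite{KM26} do pass the quadratic barrier. However, they have only slightly more columns than rows, and those columns are specially selected.

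\paragraph{Previous work in high dimension.}
The filters used in one dimension grow exponentially with $d$ on $\Z_n^d$. Dimension-independent results include randomized schemes with nearly optimal sample complexity~\cite{NSW19}, adaptive algorithms for exactly sparse spectra with cubic and nearly quadratic dependence on $k$~\cite{KVZ19,BKM}, and the recent nonadaptive algorithm of Cheraghchi and Lyu~\cite{CL26}. Morotti~\cite{Mor15} gave explicit sampling sets of quadratic size in finite vector spaces. The work closest to ours is that of Cheraghchi and Indyk~\cite{CI17}, who obtained $k^{1+\eps}\log^{O(1)}N$ samples and time on $\Z_2^d$ with the weaker $\ell_1/\ell_1$ guarantee. They hash the spectrum by linear lossless condensers and sample on subspaces. We will see that an overhead this small is impossible for such a method already on $\Z_4^d$.

\paragraph{Our contribution.}
We answer both parts of Question~\ref{q:main} affirmatively, for all finite abelian groups and all $k$. We also give a deterministic decoder that runs in time polynomial in $k$ and $\log N$, and a lower bound that identifies the groups like $\Z_4^d$ as a real obstacle. We do not construct RIP matrices, we do not reach the exponent $1+\eps$ on every group, and the polynomial in the running time has large degree.

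\section{Technical Results}

\subsection{Preliminaries}

Let $G=\Z_{N_1}\times\dots\times\Z_{N_d}$, with all $N_i\ge2$, and let $N=|G|$. Write $\T=\R/\Z$ and $e(\theta)=e^{2\pi\sqrt{-1}\theta}$, and let $\|\theta\|$ be the distance from $\theta$ to the nearest integer. For $\theta\in\T^m$ put $\|\theta\|=\max_j\|\theta_j\|$. For $f,t\in G$ let $\ip ft=\sum_if_it_i/N_i\in\T$. We normalize the spectrum by
\[
x_t=\sum_{f\in G}\wh x_f\,e(\ip ft).
\]
Let $G[p]=\{g:pg=0\}$. For a vector $v$, we write $v_S$ for its restriction to $S$ and $v^*_s$ for its $s$-th largest modulus (zero if $s>N$). The set $H(v,k)$ indexes its $k$ largest entries, and $v_{-k}=v-v_{H(v,k)}$. Logarithms are in base $2$. Arithmetic on complex numbers and evaluation of $e(\cdot)$ have unit cost.

\begin{definition}[$\ell_q/\ell_1$ guarantee]
Let $1\le q\le\infty$. A scheme has the $\ell_q/\ell_1$ guarantee with constant $C$ if, for every $x$, its output satisfies $\|\wh x-\wh x'\|_q\le Ck^{1/q-1}\|\wh x_{-k}\|_1$.
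\end{definition}

\begin{definition}[Torsion exponent]
If all $N_i$ are squarefree, let $\sigma(G)=1$. Otherwise let $\sigma(G)=\log_p(2p-1)$, where $p$ is the least prime whose square divides some $N_i$.
\end{definition}

The function $\log_p(2p-1)$ decreases in $p$, because $u\mapsto\ln(2-e^{-u})$ is concave and vanishes at $0$. Hence $\sigma(G)\le\log3<1.585$ for every $G$.

\subsection{Our results}

\subsubsection{Explicit sample sets}

\begin{theorem}[Subquadratic sample sets, Section~\ref{sec:samples}]\label{thm:main}
Let $\eps>0$, $1\le q\le\infty$ and $1\le k\le N$. In time $(k\log2N)^{O_\eps(1)}$ one can deterministically find $X\subseteq G$ with
\[
|X|\le\min\Big\{k^{\max\{\sigma(G),\,2-2/q\}},\ 2^{O_\eps(d)}k^{\max\{1,\,2-2/q\}}\Big\}\cdot k^\eps(\log2N)^{O_\eps(1)}
\]
such that the following holds for every $x\in\C^G$. If $x'$ minimizes $\|\wh x'\|_1$ subject to $x'_X=x_X$, then
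\[
\|\wh x-\wh x'\|_q\le3k^{1/q-1}\|\wh x_{-k}\|_1 .
\]
\end{theorem}

\begin{remark}
For $q\ge2$, replacing $k$ by $9k$ turns the constant $3$ into $1$. The $\ell_q/\ell_1$ guarantee implies the $\ell_\infty/\ell_1$ guarantee with parameter $\Omega(k^{1-1/q})$, so it requires $\Omega(\min\{k^{2-2/q},N\})$ samples~\cite{Gan08,NNW14}. The exponent in Theorem~\ref{thm:main} is therefore optimal up to $\eps$ on every group when $q\ge4.82$. It is optimal up to $\eps$ for every $q$ when $\sigma(G)=1$ or $d=O(1)$.
\end{remark}

\subsubsection{Sublinear-time recovery}

The minimization in Theorem~\ref{thm:main} takes time polynomial in $N$, which is exponential in the dimension. The next theorem avoids this.

\begin{theorem}[Sublinear-time recovery, Section~\ref{sec:sublinear}]\label{thm:fast}
Let $\eps,q,k$ be as above and let $\alpha\in\{1+\log3,\ 2+\log3\}$. There is a set $X\subseteq G$ with
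\[
|X|\le k^{\max\{\sigma(G),\,\alpha(1-1/q)\}+\eps}(\log2N)^{O_\eps(1)}
\]
and a deterministic algorithm that, given $x_X$ and $\xi\in(0,1/2)$, runs in time $(k\log2N\cdot\log(1/\xi))^{O_\eps(1)}$ and lists the nonzero entries of a vector $\wh x'$ with
\[
\|\wh x-\wh x'\|_q\le13k^{1/q-1}\big(\|\wh x_{-k}\|_1+\xi\|\wh x\|_1\big).
\]
The set $X$ is found deterministically, in time $N^{O_\eps(1)}$ for $\alpha=1+\log3$ and in time $(k\log2N)^{O_\eps(1)}$ for $\alpha=2+\log3$.
\end{theorem}

The term with $\xi$ is a numerical tolerance. It is absorbed under the customary polynomial bound on the signal-to-noise ratio. For $q=2$ and arbitrary $G$, the two choices of $\alpha$ give the exponents $1.585$ and $1.793$.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|l|}
\hline
 & Group & Samples & Guarantee & Decoding & Finding $X$\\ \hline
\cite{CT06,HR16} & any & $k$ & $\ell_2/\ell_1$ & $\poly(N)$ & random\\ \hline
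\cite{MZIC} & cyclic & $k^2$ & $\ell_2/\ell_1$ & $k^2$ & explicit\\ \hline
\cite{LN20} & $\Z_{2^n}$ & $k^2$ & $\ell_\infty/\ell_1$ & $k^2$ & $\poly(N)$\\ \hline
\cite{CI17} & $\Z_2^d$ & $k^{1+\eps}$ & $\ell_1/\ell_1$ & $k^{1+\eps}$ & explicit\\ \hline
Theorem~\ref{thm:main} & any & $k^{1.585}$ & $\ell_2/\ell_1$ & $\poly(N)$ & $\poly(k)$\\ \hline
Theorem~\ref{thm:main} & $\sigma(G)=1$ or $d=O(1)$ & $k^{1+\eps}$ & $\ell_2/\ell_1$ & $\poly(N)$ & $\poly(k)$\\ \hline
Theorem~\ref{thm:fast} & any & $k^{1.585}$ & $\ell_2/\ell_1$ & $\poly(k)$ & $\poly(N)$\\ \hline
Theorem~\ref{thm:fast} & any & $k^{1.793}$ & $\ell_2/\ell_1$ & $\poly(k)$ & $\poly(k)$\\ \hline
\end{tabular}
\caption{Schemes that recover all signals from one sample set. Powers of $\log N$ are omitted.}
\end{table}

\subsection{Comparing $\Z_4^d$ with $\Z_2^d$}

A hashing-based algorithm estimates each isolated frequency by a linear function of the samples. The basic requirement is that the total error of these estimates be a small fraction of $\|\wh x\|_1$. On $\Z_2^d$ this can be arranged for most of any $k$ frequencies with $k^{1+\eps}\log^{O(1)}N$ samples~\cite{CI17}. On $\Z_4^d$ it cannot.

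\begin{theorem}[Torsion barrier, Section~\ref{sec:barrier}]\label{thm:barrier}
There is an absolute constant $c>0$ with the following property. Let $G=\Z_4^d$ and $k=2^d$. Let $X\subseteq G$, let $\emptyset\ne S\subseteq G[2]$, and for $g\in S$ let $\est_g$ be a linear function of $x_X$. If
\[
\sum_{g\in S}|\est_g(x)-\wh x_g|\le\tfrac12\|\wh x\|_1\qquad\text{for all }x,
\]
then $\max\{|X|/k,\ k/|S|,\ 2\}\ge k^c$.
\end{theorem}

Our construction provides such estimates with $|S|\ge k^{1-o(1)}$ as $\eps\to0$ slowly. Thus, for this method, the best exponent on $\Z_4^d$ lies in $[1+c,\log3]$. Random sets of nearly linear size still work on $\Z_4^d$, so the theorem limits linear estimation only.

\section{Overview}

\paragraph{One quiet frequency per scale (Section~\ref{sec:samples}).}
Let $v$ be the spectrum of a signal that vanishes on $X$. For the $\ell_2/\ell_1$ guarantee it suffices to show that $v_s^*$ is somewhat smaller than $\|v\|_1/\sqrt{sk}$ for each $s\le k$. Suppose a filter isolates one of the $s$ largest frequencies, so that the $\ell_1$ mass passing through the filter is about $\|v\|_1/s$. Sampling the filtered signal on a set of bias $\sqrt{s/k}$ then gives the bound. That set has about $k/s$ points. If the filter costs $s^\sigma$ samples, the total is $s^\sigma\cdot k/s\le k^\sigma$. Only one filter from a short list has to succeed, and only for one frequency, which is far less than RIP asks for.

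Hashing followed by a second measurement inside each bucket appears in the randomized scheme of Gilbert, Strauss, Tropp and Vershynin~\cite{GSTV07}. Extractors were combined with small local measurements by Indyk~\cite{Ind07,Ind08}, and condensers were brought to Fourier sampling in~\cite{CI17}.

\paragraph{Filters (Section~\ref{sec:filters}).}
Our filters are products of $O(\log s)$ Fej\'er kernels in phases $\ip f{\tau_j}$. Selecting the $\tau_j$ from a small-bias set amounts to selecting coordinates of a codeword. Trevisan's extractor~\cite{Tre01}, which is built on the designs of Nisan and Wigderson~\cite{NW94}, does nothing but select coordinates, so it can be realized by such a filter. To keep the number of seeds small, we first shorten the code by the iterated condensing idea of Ta-Shma, Umans and Zuckerman~\cite{TUZ07}.

This analysis needs each kernel to resolve about as much as its phase reveals about the frequency. If the differences of the frequencies have large order, a kernel of order $P$ resolves $\Omega(P)$ classes with $2P-1$ samples, which is nearly lossless for large $P$. If they have order $2$, a phase carries one bit, and the right kernel is $\cos^2$, which costs three samples. This Riesz product is the source of the exponent $\log3$. A general set mixes these behaviours. We sort it into a tree of constant depth by repeated multiplication with small primes, and use the appropriate kernel on each level.

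\paragraph{Decoding and the barrier (Sections~\ref{sec:sublinear} and~\ref{sec:barrier}).}
The decoder cannot tell which filters are good. It therefore keeps a list of candidates, fits their coefficients by a small convex program, and searches the residual for new candidates. The quiet frequency ensures progress. For the barrier, we show that an efficient filter forces a large part of $X$ to resemble a subgroup of $\Z_4^d$ that is injective modulo $2$. No such subgroup exists.

\section{Technical Toolkit}

Fix $0<\gamma\le1/100$; at the end it will be a small multiple of $\eps$. We write $A\lesssim B$ for $A\le B(\log2N)^{O_\gamma(1)}$. All sparsity parameters are at most $4N$, so their logarithms are $\lesssim1$. Fix an integer $P\ge2$ with $(2P)^\gamma\ge12$ and let $Q=\lcm(1,\dots,P)$. Fix $\zeta>0$, with $1/\zeta$ an integer, such that
\begin{equation}\label{eq:zeta}
\zeta\le\frac1{2P},\qquad1+2\pi P^2\zeta\le2^{\gamma/2},\qquad1-2\pi P\zeta\ge2^{-\gamma/2}.
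\end{equation}
These constants depend only on $\gamma$. Every list below is computed in time polynomial in its length, its parameters and $\log N$.

\subsection{Filter Functions}

For $2\le a\le P$ consider the Fej\'er kernel and its local maximum,
\[
K_a(\theta)=\Big(\frac{\sin\pi a\theta}{a\sin\pi\theta}\Big)^2=\sum_{|h|<a}\frac{a-|h|}{a^2}e(h\theta),
\qquad K_a^+(\theta)=\max_{\|\delta\|\le\zeta}K_a(\theta+\delta).
\]
The coefficients are nonnegative and sum to $1$, so $K_a(0)=1$ and $|K_a'|\le2\pi a$.

\begin{lemma}\label{lem:fejer}
\begin{enumerate}
\item[(i)] $K_a(\theta)\ge2^{-\gamma/2}$ if $\|\theta\|\le\zeta$, and $K_a(\theta)\ge4/\pi^2$ if $\|\theta\|\le1/(2a)$.
\item[(ii)] $\sum_{z=0}^{a-1}K_a^+(\theta-z/a)\le2^{\gamma/2}$ for every $\theta$.
\item[(iii)] If $\T$ is cut into $2P$ equal arcs $I$, then $\sum_I\sup_{\varphi\in I}K_P^+(\theta-\varphi)\le9$ for every $\theta$.
\end{enumerate}
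\end{lemma}
\begin{proof}
Part (i) follows from the derivative bound and from $2y/\pi\le\sin y\le y$ on $[0,\pi/2]$. For (ii), use $\sum_zK_a(\theta-z/a)=1$ and $K_a^+\le K_a+2\pi a\zeta$. For (iii), use $K_P(\theta)\le\min\{1,(2P\|\theta\|)^{-2}\}$. The five arcs nearest to $\theta$ contribute at most $5$, and the others at most $2\sum_{i\ge1}i^{-2}<4$.
\end{proof}

\begin{definition}[Filter]
A filter $R$ of length $m\ge0$ is a sequence of pairs $(a_j,\tau_j)$, $j=1,\dots,m$, with $2\le a_j\le P$ and $\tau_j\in G$. For $f\in G$ and $\theta\in\T^m$ put
\[
\theta_R(f)=(\ip f{\tau_j})_{j},\qquad R(\theta)=\prod_jK_{a_j}(\theta_j),\qquad R^+(\theta)=\prod_jK^+_{a_j}(\theta_j).
\]
Its support is $\Gamma_R=\{\sum_jh_j\tau_j:|h_j|<a_j\}$. The \emph{load} of a set $U\subseteq G$ under $R$ is
\[
\sup_{\theta\in\T^m}\ \sum_{g\in U}R^+(\theta-\theta_R(g)).
\]
The \emph{net} of $R$ consists of the $\zeta^{-m}$ points of $\T^m$ whose coordinates are multiples of $\zeta$.
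\end{definition}

Expanding the kernels shows that, for $b\in G$ and $\theta\in\T^m$,
\begin{equation}\label{eq:filter}
\sum_f\wh x_f\,R(\theta_R(f)-\theta)\,e(\ip fb)=\sum_{h}\Big(\prod_j\frac{a_j-|h_j|}{a_j^2}e(-h_j\theta_j)\Big)x_{b+\sum_jh_j\tau_j}.
\end{equation}
So the samples on $b+\Gamma_R$ determine the filtered signal at $b$, for every centre $\theta$.

\subsection{Small-Bias Sets}

The next lemma uses the expander recursion and derandomized squaring of~\cite{INW94,RV05}.

\begin{lemma}\label{lem:coeff}
Given $n\ge1$ and $\delta,\beta\in(0,1/2]$, one can list a multiset $\mathcal A\subseteq\Z^n$, whose size is a power of $4$ and at most $(n/\delta)^{O(\log(1/\beta))}$, such that $|\E_{a\in\mathcal A}e(a\cdot\theta)|\le\beta$ for all $\theta\in\T^n$ with $\|\theta\|\ge\delta$.
\end{lemma}
\begin{proof}
For every power of $4$ there is an explicit graph with that many vertices, whose degree is a fixed power of $4$ and whose nontrivial normalized eigenvalues have modulus at most $1/10$. A power of the Margulis--Gabber--Galil graph will do~\cite{HLW06}. For functions $\phi,\psi$ bounded by $1$ and a random edge $(a,a')$, we then have $|\E\phi(a)\psi(a')|\le|\E\phi||\E\psi|+1/10$.

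First let $\beta=1/2$. Padding with zeros, assume that $n$ is a power of $2$. For $n=1$ take $\{0,\dots,M-1\}$, where $M$ is the least power of $4$ with $M\ge1/\delta$; the bias is at most $1/(2M\delta)$. To pass from $n$ to $2n$, concatenate the endpoints of each edge of the graph on the current multiset. One half of $\theta$ has norm at least $\delta$, so the bias is at most $0.6$. Then add the endpoints of each edge of the graph on the new multiset. The bias becomes at most $0.6^2+0.1<1/2$, and the size has grown by a constant factor. For general $\beta$, add $\lceil\log(1/\beta)\rceil$ independent copies.
\end{proof}

Let $e_i$ be the standard generators of $G$ and let
\[
\mathbf t^0=(2^je_i:\ 1\le i\le d,\ 0\le j\le\lceil\log N_i\rceil).
\]
This tuple has length $n_0\le3\log N$. By repeated doubling, every $f\ne0$ has $\|\ip ft\|\ge1/4$ for some entry $t$ of $\mathbf t^0$.

A multiset $B\subseteq G$ has \emph{bias} $\mu$ if $|\E_{b\in B}e(\ip fb)|\le\mu$ for all $f\ne0$. We use a theorem of Jeronimo, Mittal, Roy and Wigderson~\cite{JMRW22}, which extends the work of Ta-Shma~\cite{TaS17} (see also~\cite{JM21}). It states that a symmetric multiset $B_0$ of bias $1/2$ can be converted, with $\poly(|B_0|/\mu)$ group operations, into a multiset of bias $\mu$ and size $O(|B_0|\mu^{-2-o(1)})$, where $o(1)\to0$ as $\mu\to0$. Applying the vectors of Lemma~\ref{lem:coeff} to $\mathbf t^0$ and adding negatives gives a suitable $B_0$.

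\begin{lemma}\label{lem:bias}
For $0<\mu<1$ one can list a multiset of bias $\mu$ and size at most $C_\gamma\mu^{-2-\gamma}(\log2N)^{O(1)}$.
\end{lemma}

\subsection{Hash Functions}

We use the weak designs of Raz, Reingold and Vadhan~\cite{RRV02}. Given $\ell,m\ge1$ and $\rho>1$, let $w=\ell\lceil\ell/\ln\rho\rceil$. In time $\poly(m,w)$ one can find $\ell$-element sets $I_1,\dots,I_m\subseteq\{1,\dots,w\}$ with $\sum_{i<j}2^{|I_i\cap I_j|}\le\rho m$ for every $j$. For a seed $y\in\{0,1\}^w$ define the \emph{table}
\[
Z_{j,y}=\{y'|_{I_i}:\ i<j,\ y'\text{ agrees with }y\text{ outside }I_j\}\subseteq\{0,1\}^\ell .
\]
It has at most $\rho m$ elements, does not depend on $y|_{I_j}$, and contains $y|_{I_i}$ for all $i<j$. The following is an entropy form of Trevisan's argument. We write $\Ent$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
Let $c_z$, $z\in\{0,1\}^\ell$, be functions on a finite set $U$ with $\Pr_z[c_z(g)=c_z(g')]\le\pi_0$ for all $g\ne g'$. Let $M$ satisfy $\pi_0+1/M\le1$. Let $\beta_{j,y}$ be the fraction of $U$ that lies in fibres of the map $(c_z)_{z\in Z_{j,y}}$ of size less than $M$. Put $h_y=(c_{y|_{I_1}},\dots,c_{y|_{I_m}})$. Then, for $g$ uniform in $U$,
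\[
\E_y\Ent(h_y(g))\ \ge\ \log\frac1{\pi_0+1/M}\cdot\sum_{j=1}^m\E_y(1-\beta_{j,y}).
\]
\end{lemma}
\begin{proof}
By the chain rule, and because further conditioning lowers entropy,
\[
\Ent(h_y(g))\ge\sum_j\Ent\big(c_{y|_{I_j}}(g)\ \big|\ (c_z(g))_{z\in Z_{j,y}}\big).
\]
Fix $j$ and the bits of $y$ outside $I_j$. This fixes the fibres, while $y|_{I_j}$ is still uniform. On a fibre of size at least $M$, the collision probability of $c_{y|_{I_j}}$ has mean at most $\pi_0+1/M$. Entropy is at least minus the logarithm of the collision probability, and Jensen's inequality finishes the proof.
\end{proof}

\section{Explicit Filters}\label{sec:filters}

The goal of this section is the following statement.

\begin{proposition}\label{prop:filters}
For every $s$ one can list a family $\mathcal F_s$ of $\lesssim s^\gamma$ filters, each of length at most $\log s$ and with
\[
|\Gamma_R|\le\min\{s^{\sigma(G)},\ 2^{O_\gamma(d)}s\},
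\]
such that every $S\subseteq G$ of size $s$ has a subset $S'$ with $|S'|\gtrsim s^{1-7\gamma}$ whose load under some $R\in\mathcal F_s$ is at most $s^\gamma$.
\end{proposition}

\subsection{Shortening the description of a frequency}

A tuple $(t_1,\dots,t_n)\in G^n$ \emph{separates} $U$ if any two distinct $g,g'\in U$ satisfy $\|\ip{g-g'}{t_i}\|\ge1/(64n)$ for some $i$. The tuple $\mathbf t^0$ separates $G$.

\begin{lemma}\label{lem:short}
For every $u$ one can list $(\log2N)^{O(1)}$ tuples of length $O(\log^42u)$ such that every $U\subseteq G$ with $1\le|U|\le u$ has a subset of size at least $|U|/(3\log N)^4$ that is separated by one of them.
\end{lemma}
\begin{proof}
Let $m=\lfloor12\log u\rfloor+1$. We describe a step that applies to a tuple $(t_i)$ of length $n>(3m)^4$. Take $\mathcal A=\{a_z\}_{z\in\{0,1\}^\ell}$ from Lemma~\ref{lem:coeff} with $\delta=1/(64n)$ and $\beta=1/4$, and put $\tau_z=\sum_ia_{z,i}t_i$. Take a design with $\rho=\sqrt n$. Since $\ell=O(\log n)$, also $w=O(\log n)$. The \emph{successors} of the tuple are the tuples $(\tau_z)_{z\in Z_{j,y}}$, padded with zeros to length $n'=\lceil m\sqrt n\rceil\le n^{3/4}$. There are at most $m2^w=n^{O(1)}$ of them.

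Suppose that $(t_i)$ separates $U$. We claim that a successor separates a subset of size at least $|U|/28$. For each $z$ cut $\T$ into $8$ equal arcs, and let $c_z(g)$ be the arc containing $\ip g{\tau_z}$. By averaging, we can rotate the arcs so that at most a $1/(4n')$ fraction of $U$ has its phase at distance less than $1/(64n')$ from an endpoint. These rotations are used only in the analysis.

For distinct $g,g'\in U$ we have $\E_z[1+\cos2\pi\ip{g-g'}{\tau_z}]\le5/4$. The bracket is nonnegative, and it is at least $1+\cos(\pi/4)$ when $c_z(g)=c_z(g')$. So Lemma~\ref{lem:entropy} applies with $\pi_0=3/4$ and $M=8$. As $\log(8/7)>1/6$ and $\Ent(h_y(g))\le\log u$, it gives $\sum_j\E_y(1-\beta_{j,y})\le6\log u<m/2$. Hence $\beta_{j,y}>1/2$ for some $j$ and $y$.

Start with the elements in the small fibres of this table, and discard those that are close to an endpoint for some $z\in Z_{j,y}$. At least $|U|/4$ elements remain. Keep one from each fibre, which leaves at least $|U|/28$. Any two of them lie in different arcs, away from the endpoints, for some $z\in Z_{j,y}$. This proves the claim.

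Begin with $\mathbf t^0$ and take all successors until the length is at most $(3m)^4$. The product of the lengths encountered is at most $n_0^4$. A step at length $n$ multiplies the number of tuples by $n^{O(1)}$ and loses a factor $28\le n$.
\end{proof}

\subsection{Sets of a single type}

For a prime $p\le P$, a set has \emph{type $p$} if it lies in a coset of $G[p]$. It has \emph{type $\infty$} if multiplication by $Q$ is injective on it.

\begin{lemma}\label{lem:type}
Let $p$ be a prime at most $P$, or $p=\infty$. For every $u$ one can list a family $\mathcal H(p,u)$ of $\lesssim u^\gamma$ filters such that:
\begin{enumerate}
\item[(i)] each has length at most $\log u$ and $|\Gamma_R|\le u^{\sigma(G)}$; moreover $|\Gamma_R|\le2^du$ if $p=\infty$ or $u\le p^d$;
\item[(ii)] every set $U$ of type $p$ and size $u$ has a subset $U'$ with $|U'|\gtrsim u^{1-5\gamma}$ whose load under one of them is at most $u^\gamma$.
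\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Construction.} For $p=\infty$ put $A=2P$ and $a=P$. Otherwise put $A=a=p$. Let $u_1=u/(3\log N)^4$ and $M=\lceil P/\gamma\rceil$. Let $m$ be the largest positive integer with $MA^{(1+\gamma)m}\le\gamma u_1$. If there is none, then $u\lesssim1$, and the empty filter with a singleton $U'$ proves the lemma. Otherwise
\[
u^{1-\gamma}\lesssim A^m\le u .
\]
For each tuple $(t_1,\dots,t_n)$ from Lemma~\ref{lem:short}, take $\mathcal A=\{a_z\}_{z\in\{0,1\}^\ell}$ from Lemma~\ref{lem:coeff} with $\delta=1/(64nQ)$ and $\beta=\gamma/P$, and put $\tau_z=\sum_ia_{z,i}t_i$. If $p$ is finite, multiply $\tau_z$ by an integer that is $1$ modulo $p$ and is divisible by the largest divisor of $N$ coprime to $p$. This does not change $\ip f{\tau_z}$ for $f\in G[p]$, and it makes the order of $\tau_z$ a power of $p$.

Take a design with $\rho=1+\gamma$, and include the filter $((a,\tau_{y|_{I_j}}))_{j\le m}$ for every seed $y$. Here $\ell=O_\gamma(\log\log4u)$ and $w=O_\gamma(\ell^2)$, so $2^w\le C_\gamma u^\gamma$.

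\emph{Part (i).} For $p=\infty$ we have $|\Gamma_R|\le(2P-1)^m\le u$. For finite $p$ we have $|\Gamma_R|\le(2p-1)^m$. This is at most $u^{\sigma(G)}$ if $p^2$ divides some $N_i$, and at most $2^du$ if $u\le p^d$, since then $m\le d$. If $p^2$ divides no $N_i$, then $p\tau_z=0$, and so $|\Gamma_R|\le p^m\le u$.

\emph{Part (ii).} Apply Lemma~\ref{lem:short} to $U$ if $p$ is finite, and to $QU$ if $p=\infty$. We get a tuple $(t_i)$ and a set $U_1\subseteq U$ with $|U_1|\ge u_1$ such that the tuple separates $U_1$, respectively $QU_1$. Let $f$ be the difference of two distinct elements of $U_1$, and let $\theta=(\ip f{t_i})_i$. Then $\|h\theta\|\ge\delta$ for $1\le h<a$. For finite $p$ this is because $\theta$ has order $p$. For $p=\infty$ it is because $h$ divides $Q$ and $\|Q\theta\|\ge1/(64n)$. Consequently
\begin{equation}\label{eq:meanK}
\E_zK_a(\ip f{\tau_z})\le1/a+\gamma/P .
\end{equation}

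For finite $p$ let $c_z(g)=\ip g{\tau_z}$. On $U_1$ it takes values in a translate of $\{0,1/p,\dots,(p-1)/p\}$. By~\eqref{eq:meanK}, we can take $\pi_0$ with $\pi_0+1/M\le(1+2\gamma)/p$. For $p=\infty$ let $c_z(g)$ be the arc of Lemma~\ref{lem:fejer}(iii) that contains $\ip g{\tau_z}$. By~\eqref{eq:meanK} and Lemma~\ref{lem:fejer}(i), we can take $\pi_0=5/P$, so that $\pi_0+1/M\le12/A$. In both cases $c_z$ takes at most $A$ values and $\pi_0+1/M\le A^{3\gamma-1}$.

Each table has at most $A^{(1+\gamma)m}$ fibres, so $\beta_{j,y}\le\gamma$ by the choice of $m$. Lemma~\ref{lem:entropy} gives a seed $y$ with $\Ent(h_y(g))\ge(1-4\gamma)m\log A$. Thus $h_y$ takes at least $A^{(1-4\gamma)m}\gtrsim u^{1-5\gamma}$ values on $U_1$. Let $U'$ contain one element for each value. Summing over all possible values of $h_y$, one coordinate at a time, bounds the load of $U'$ by $2^{\gamma m/2}$ for finite $p$ and by $9^m$ for $p=\infty$; see Lemma~\ref{lem:fejer}(ii) and (iii). Both bounds are at most $A^{\gamma m}\le u^\gamma$.
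\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Proposition~\ref{prop:filters}]
Write $Q=p_1\cdots p_r$ as a product of primes, and extend the sequence $(p_i)$ with period $r$. Let $J=\lceil1/\gamma\rceil$ and $M_i=p_1\cdots p_i$, so that $M_0=1$ and $M_{jr}=Q^j$.

\emph{Construction.} Choose $0\le j<J$ and powers of two $u_1,\dots,u_{jr},u_*$ with product at most $s$ and $u_i\le p_i^d$. Choose filters $R_i\in\mathcal H(p_i,u_i)$ and $R_*\in\mathcal H(\infty,u_*)$. Multiply the group elements in $R_i$ by $M_{i-1}$ and those in $R_*$ by $M_{jr}$, and concatenate the results into a filter $R$. Then
\[
\theta_R(g)=\big(\theta_{R_1}(M_0g),\dots,\theta_{R_{jr}}(M_{jr-1}g),\ \theta_{R_*}(M_{jr}g)\big).
\]
Let $\mathcal F_s$ contain all filters obtained in this way. There are $O_\gamma(1)$ factors, so the bounds on the number of filters, their lengths and their supports follow from Lemma~\ref{lem:type}.

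\emph{A regular tree.} Given $S$, form a forest whose nodes at level $i$ are the elements of $M_iS$, for $0\le i\le Jr$. The parent of a node $v$ at level $i-1$ is $p_iv$. The children of a node at level $i$ therefore form a set of type $p_i$.

Process the levels $i=1,\dots,Jr$ in turn. Group the nodes at level $i$ by their number of children, rounded down to a power of two. Keep the group with the most leaves, and delete children until each of its nodes has exactly that power of two, say $u_i$. At this stage all nodes at level $i-1$ have equally many leaves, so the number of leaves drops by a factor of at most $2\log(2s)$. In the end $\gtrsim s$ leaves remain, and $u_i\le|G[p_i]|\le p_i^d$.

Since $\prod_iu_i\le s$, there is a $j<J$ with $\prod_{jr<i\le(j+1)r}u_i\le s^\gamma$. Below each node at level $(j+1)r$, keep just one node at level $jr$. The nodes kept have distinct multiples by $Q$, so they form a set of type $\infty$. Reduce its size to a power of two $u_*$, losing at most half, and attach its elements to a new root. We now have a regular tree with
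\[
s^{1-\gamma}\lesssim u_*u_1\cdots u_{jr}\le s
\]
leaves, in which the children of every internal node form a set of a single type.

\emph{Choosing the filter.} For each internal node $v$, Lemma~\ref{lem:type} gives a filter $R(v)$ and a subset $U'(v)$ of its children. Keep a leaf if its path from the root passes from each $v$ into $U'(v)$. This keeps $\gtrsim s^{(1-\gamma)(1-5\gamma)}$ leaves. The filters $R(v)$ along a path form one of $\lesssim s^\gamma$ sequences. Let $S'$ be the largest class of kept leaves with the same sequence, and let $R\in\mathcal F_s$ be the corresponding concatenation. Then $|S'|\gtrsim s^{1-7\gamma}$.

In $\sum_{g\in S'}R^+(\theta-\theta_R(g))$, the factor that comes from $R_i$ depends only on the ancestor $M_{i-1}g$. Sum from the leaves upward. Each sum over the children of a node at level $i$ costs a factor of at most $u_i^\gamma$, and the root costs at most $u_*^\gamma$. So the load is at most $s^\gamma$.
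\end{proof}

\section{Subquadratic Sample Sets}\label{sec:samples}

Rounding up, assume that $k$ is a power of two. From now on $s$ ranges over the powers of two up to $k$.

\begin{lemma}[Quiet frequency]\label{lem:quiet}
There is a computable $W$ with $k^{8\gamma}\le W\lesssim k^{8\gamma}$ such that the following holds. Let $|S|=s$, and for each $R\in\mathcal F_s$ let $\nu_R$ be a nonnegative measure of mass at most $Y$ on the torus of $R$. Then there are $g\in S$ and $R\in\mathcal F_s$ with
\[
\int R^+(\theta-\theta_R(g))\,d\nu_R(\theta)\le WY/s .
\]
\end{lemma}
\begin{proof}
Take $R$ and $S'$ from Proposition~\ref{prop:filters}. The integrals for $g\in S'$ sum to at most $s^\gamma Y$, and $|S'|\gtrsim s^{1-7\gamma}$.
\end{proof}

Put
\[
b_s=s^{-1/q}k^{1/q-1},\qquad\eta=\frac1{8\log(2k)},\qquad\mu_s=\frac{\eta\,s\,b_s}W=\frac\eta W\Big(\frac sk\Big)^{1-1/q}.
\]

\begin{lemma}\label{lem:dyadic}
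If $v_s^*\le\eta b_sY$ for every $s$, then $\|v_{H(v,k)}\|_1\le Y/8$ and $\|v_{H(v,k)}\|_q\le k^{1/q-1}Y/8$.
\end{lemma}
\begin{proof}
The entries of ranks $s,\dots,2s-1$ have $\ell_1$ norm at most $\eta Y$ and $\ell_q$ norm at most $\eta k^{1/q-1}Y$. There are $\log(2k)$ such blocks.
\end{proof}

We will also use the standard inequality $\|v_{-k}\|_q\le k^{1/q-1}\|v\|_1$, which follows from $v^*_{k+1}\le\|v\|_1/k$.

Let $B_s$ be a multiset of bias $\mu_s$ from Lemma~\ref{lem:bias}, and define
\[
X_0=\bigcup_s\bigcup_{R\in\mathcal F_s}(\Gamma_R+B_s).
\]
For $R\in\mathcal F_s$, $g\in G$ and a spectrum $v$, let
\[
\est_{R,g}(v)=\sum_fv_f\,R(\theta_R(f)-\theta_R(g))\E_{b\in B_s}e(\ip{f-g}b).
\]
By~\eqref{eq:filter}, this is a linear function of the samples on $X_0$ of the signal with spectrum $v$. The term $f=g$ equals $v_g$, so
\begin{equation}\label{eq:est}
|\est_{R,g}(v)-v_g|\le\mu_s\sum_f|v_f|\,R(\theta_R(f)-\theta_R(g)).
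\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X=X_0$.

\emph{Number of samples.} Lemma~\ref{lem:bias} gives $|B_s|\lesssim k^{18\gamma}(k/s)^{2-2/q}$. Since $|\mathcal F_s|\lesssim k^\gamma$ and $|\Gamma_R|\le s^{\sigma(G)}$,
\[
|X_0|\lesssim k^{19\gamma}\max_ss^{\sigma(G)}(k/s)^{2-2/q}=k^{\max\{\sigma(G),\,2-2/q\}+19\gamma}.
\]
The other bound on $|\Gamma_R|$ gives the other bound in the theorem. Choose $\gamma\le\eps/19$.

\emph{Recovery.} Let $v=\wh x-\wh x'$. Its signal vanishes on $X_0$, so all $\est_{R,g}(v)$ are zero. For $s\le N$ apply Lemma~\ref{lem:quiet} to $S=H(v,s)$, with $\nu_R$ placing mass $|v_f|$ at $\theta_R(f)$ for each $f$. For the resulting $g$, inequality~\eqref{eq:est} gives
\[
v_s^*\le|v_g|\le\mu_sW\|v\|_1/s=\eta b_s\|v\|_1 .
\]
So Lemma~\ref{lem:dyadic} applies with $Y=\|v\|_1$. We finish by the null space argument of~\cite{CDD09}. With $H=H(\wh x,k)$, the inequality $\|\wh x'\|_1\le\|\wh x\|_1$ implies
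\[
\|v\|_1\le2\|\wh x_{-k}\|_1+2\|v_H\|_1\le2\|\wh x_{-k}\|_1+\|v\|_1/4 .
\]
Hence $\|v\|_1\le\frac83\|\wh x_{-k}\|_1$, and $\|v\|_q\le\frac98k^{1/q-1}\|v\|_1\le3k^{1/q-1}\|\wh x_{-k}\|_1$.
\end{proof}

\section{Sublinear-Time Algorithm}\label{sec:sublinear}

Let $k_0$ denote the sparsity in Theorem~\ref{thm:fast}. We use the notation of Section~\ref{sec:samples}, with $k$ the least power of two that is at least $2k_0$.

\subsection{Locating heavy frequencies}

\begin{lemma}\label{lem:locate}
Let $0<\phi<1$ and $\alpha\in\{1+\log3,2+\log3\}$. There is a set $I\subseteq G$ with $|I|\lesssim\phi^{-\alpha-O(\gamma)}$ such that, from the samples on $I$ of a signal with spectrum $v\ne0$, one can compute in time $(\phi^{-1}\log2N)^{O_\gamma(1)}$ a list containing every $g$ with $|v_g|\ge\phi\|v\|_1$. The set $I$ is found within the same time bound for $\alpha=2+\log3$, and in time $(N/\phi)^{O_\gamma(1)}$ for $\alpha=1+\log3$.
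\end{lemma}
\begin{proof}
Let $m$ be the least integer with $2^{(1-\gamma)m}\ge300/\phi$. Put $\kappa=4\pi\zeta$, so that $K_2^+\le K_2+\kappa$ and, by~\eqref{eq:zeta}, $1+2\kappa\le2^{\gamma/2}$. For $\tau\in G^m$ let $F_\tau(f)=\prod_j(K_2(\ip f{\tau_j})+\kappa)$. We first find a multiset $\mathcal B\subseteq G^m$ with
\begin{equation}\label{eq:riesz}
\E_{\tau\in\mathcal B}F_\tau(f)\le3\cdot2^{-m}(1+2\kappa)^m\qquad\text{for all }f\ne0 .
\end{equation}

For $\alpha=2+\log3$, take a multiset of bias $2^{-m}$ in the group $G^m$, of size $\lesssim2^{(2+2\gamma)m}$. As a function of $\tau$, $F_\tau(f)$ is the constant $(1/2+\kappa)^m$ plus a nonnegative combination of nontrivial characters of total weight at most $(1+\kappa)^m$. This gives~\eqref{eq:riesz}.

For $\alpha=1+\log3$, we use conditional expectations. Let $\bar F_\tau=F_\tau/(1+\kappa)^m\in[0,1]$. For $f\ne0$, its mean over $\tau\in G^m$ is $p_0=((1/2+\kappa)/(1+\kappa))^m$. Choose $D=\lceil2^m\log N\rceil$ tuples, one coordinate at a time, so that the conditional expectation of $\sum_{f\ne0}\prod_{\tau\in\mathcal B}(1+\bar F_\tau(f))$ never increases. The final value is at most $N(1+p_0)^D$. Since $2^y\le1+y$ on $[0,1]$, we get $\sum_\tau\bar F_\tau(f)\le\log N+2Dp_0$ for each $f\ne0$, and~\eqref{eq:riesz} follows.

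For $\tau\in\mathcal B$ let $R_\tau=((2,\tau_j))_j$, whose support has at most $3^m$ points. Let $I$ be the union of the sets $b+\Gamma_{R_\tau}$, where $\tau\in\mathcal B$ and $b$ is $0$ or an entry of $\mathbf t^0$. It has the stated size.

Suppose $|v_g|\ge\phi\|v\|_1$. By~\eqref{eq:riesz}, some $\tau$ has $\sum_{f\ne g}|v_f|F_\tau(f-g)\le3\cdot2^{-(1-\gamma/2)m}\|v\|_1$. Centre $R_\tau$ at a net point within $\zeta$ of $\theta_{R_\tau}(g)$. In the filtered spectrum, the entry at $g$ has modulus at least $2^{-\gamma m/2}|v_g|$, and the other entries together have at most $1/100$ of that. So the ratio of the filtered samples at $2^je_i$ and at $0$ gives $2^jg_i/N_i\in\T$ to within $1/20$.

As in the $1$-sparse routine of~\cite{LN20}, these phases determine $g$. If $g_i/N_i$ is known to within $2^{-j}/20$, then the phase for $j+1$ determines it to within $2^{-j-1}/20$. At $j=\lceil\log N_i\rceil$ we round. The algorithm runs this procedure for every $\tau$ and every net point, and lists all the results.
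\end{proof}

\subsection{Estimation on a list}

For a list $L\subseteq G$, consider the following convex program $\mathcal P(L)$. Its variables are a vector $z$ supported on $L$, a number $\lambda$, and, for each $s$ and $R\in\mathcal F_s$, a nonnegative measure $\nu_R$ on the net of $R$. It minimizes $\|z\|_1+\lambda$, subject to each $\nu_R$ having mass at most $\lambda$ and
\[
|\est_{R,g}(\wh x-z)|\le\mu_s\int R^+(\theta-\theta_R(g))\,d\nu_R(\theta)\qquad(R\in\mathcal F_s,\ g\in L).
\]
Each net has at most $\zeta^{-\log k}=k^{O_\gamma(1)}$ points, and the data of the program depend on $x$ only through $x_{X_0}$.

Let $\Xi=\xi\max_{t\in X_0}|x_t|\le\xi\|\wh x\|_1$. If $\Xi=0$, then zero is an optimal solution. Otherwise scale so that the maximum is $1$. Then $|\est_{R,g}(\wh x)|\le1$, and each $g$ has a net point at which the integrand is $1$. Taking $z=0$, mass $2/\mu_s$ at every net point and $\lambda$ large enough therefore gives a feasible point of polynomial norm, surrounded by a feasible ball of inverse polynomial radius. So the ellipsoid method~\cite{GLS} finds a feasible solution within $\Xi$ of the optimum in time $(|L|+k\log2N+\log(1/\xi))^{O_\gamma(1)}$.

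Put $H=H(\wh x,k)$ and $T=\|\wh x_{-k}\|_1+\Xi$.

\begin{lemma}\label{lem:program}
Let $z$ come from such a solution of $\mathcal P(L)$. Let $v=\wh x_L-z$ and $E=\|\wh x_{G\setminus L}\|_1$. Then
\[
\|v\|_1\le2E+3T\qquad\text{and}\qquad\|v_{H(v,k)}\|_q\le\tfrac38k^{1/q-1}(E+T).
\]
\end{lemma}
\begin{proof}
The choice $z=\wh x_L$, $\lambda=E$ is feasible. To see this, put mass $|\wh x_f|$ at a net point within $\zeta$ of $\theta_R(f)$ for each $f\notin L$, and use~\eqref{eq:est}. So the computed solution has $\|z\|_1+\lambda\le\|\wh x_L\|_1+E+\Xi$. Splitting the coordinates according to $H$ gives $\|z\|_1\ge\|\wh x_L\|_1+\|v\|_1-2\|v_H\|_1-2\|\wh x_{-k}\|_1$. Hence
\begin{equation}\label{eq:cone}
\|v\|_1+\lambda\le E+2T+2\|v_H\|_1 .
\end{equation}

For $g\in L$ we have $\est_{R,g}(v)=\est_{R,g}(\wh x-z)-\est_{R,g}(\wh x_{G\setminus L})$. The constraints and two uses of~\eqref{eq:est} give
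\[
|v_g|\le\mu_s\int R^+(\theta-\theta_R(g))\,d\nu_R'(\theta).
\]
Here $\nu_R'$ is $\nu_R$ plus a mass $|v_f|+|(\wh x_{G\setminus L})_f|$ at $\theta_R(f)$ for each $f$. Its total mass is at most $Y=\lambda+\|v\|_1+E$. If $v_s^*\ne0$ then $H(v,s)\subseteq L$, and Lemma~\ref{lem:quiet} gives $v^*_s\le\eta b_sY$. By Lemma~\ref{lem:dyadic}, $\|v_H\|_1\le Y/8$. Substituting in~\eqref{eq:cone} yields $\|v\|_1+\lambda\le2E+3T$. Thus $Y\le3(E+T)$, and Lemma~\ref{lem:dyadic} gives the second claim.
\end{proof}

\subsection{The algorithm}

Let $\phi_s=s^{-\gamma}\mu_s$, and let $I_s$ be the set from Lemma~\ref{lem:locate} for $\phi_s$. The sample set is
\[
X=X_0\cup\bigcup_s\bigcup_{R\in\mathcal F_s}(\Gamma_R+I_s).
\]
Start with $L=\emptyset$ and repeat the following $k+1$ times.
\begin{enumerate}
\item Solve $\mathcal P(L)$ to obtain $z$. Compute the samples on $X$ of the residual, whose spectrum is $r=\wh x-z$.
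\item For every $s$, every $R\in\mathcal F_s$ and every net point $\theta$, use~\eqref{eq:filter} to obtain the samples on $I_s$ of the spectrum $r'_f=r_fR(\theta_R(f)-\theta)$. Apply Lemma~\ref{lem:locate} to them and add its output to $L$.
\end{enumerate}
Finally solve $\mathcal P(L)$ once more and return $\wh x'=z$.

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
We have $1/\phi_s\lesssim k^{9\gamma}(k/s)^{1-1/q}$ and $\alpha>2$. As in Section~\ref{sec:samples}, it follows that $|X|\lesssim k^{\max\{\sigma(G),\alpha(1-1/q)\}+O(\gamma)}$. Each round adds $(k\log2N)^{O_\gamma(1)}$ elements to $L$, which gives the running time. Take $\gamma$ to be a small enough multiple of $\eps$.

Since $|H|\le k$, some round adds no new element of $H$. Let $L$ and $r$ be the list and the residual in step 1 of that round. We claim that
\[
(\wh x_{H\setminus L})^*_s\le\eta b_s\|r\|_1\qquad\text{for every }s .
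\]
Otherwise there is a set $S\subseteq H\setminus L$ of size $s$ on which $|r_g|=|\wh x_g|>\eta b_s\|r\|_1$. Lemma~\ref{lem:quiet} gives $g\in S$ and $R\in\mathcal F_s$ with $\sum_f|r_f|R^+(\theta_R(f)-\theta_R(g))\le W\|r\|_1/s$. For a net point $\theta$ within $\zeta$ of $\theta_R(g)$, the filtered spectrum satisfies
\[
\|r'\|_1\le W\|r\|_1/s,\qquad|r'_g|\ge s^{-\gamma}|r_g|>s^{-\gamma}\mu_sW\|r\|_1/s\ge\phi_s\|r'\|_1 .
\]
So step 2 adds $g$, a contradiction.

By Lemma~\ref{lem:dyadic}, $\|\wh x_{H\setminus L}\|_1\le\|r\|_1/8$, and so $E\le T+\|r\|_1/8$. By Lemma~\ref{lem:program}, $\|r\|_1=\|v\|_1+E\le3E+3T$. Together these give $\|r\|_1\le9.6\,T$. Therefore
\[
E\le3T\qquad\text{and}\qquad\|\wh x_{H\setminus L}\|_q\le1.2\,k^{1/q-1}T .
\]
Both bounds persist as $L$ grows. For the final list, Lemma~\ref{lem:program} gives $\|v\|_1\le9T$ and hence $\|v\|_q\le(1.5+9)k^{1/q-1}T$. The remaining error is supported outside $H\cup L$. Since $k\ge2k_0$, its $\ell_q$ norm is at most $\|\wh x_{-k}\|_q\le k_0^{1/q-1}\|\wh x_{-k_0}\|_1$. The three contributions sum to at most $13k_0^{1/q-1}(\|\wh x_{-k_0}\|_1+\xi\|\wh x\|_1)$.
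\end{proof}

\section{Filters and Additive Combinatorics}\label{sec:barrier}

We use two results about a subset $Y$ of $\Z_4^d$, with $K\ge2$.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers; see~\cite{TV06}.) If $y_1+y_2=y_3+y_4$ has at least $|Y|^3/K$ solutions in $Y$, then some $Y'\subseteq Y$ has $|Y'|\ge K^{-O(1)}|Y|$ and $|Y'+Y'|\le K^{O(1)}|Y'|$.
\item (Gowers, Green, Manners and Tao~\cite{GGMT}.) If $|Y+Y|\le K|Y|$, then $Y$ is covered by $K^{O(1)}$ cosets of a subgroup of size at most $|Y|$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $K=\max\{|X|/k,k/|S|,2\}$ and $V=G[2]=2G$. The subgroup $V$ has $k$ elements and $k$ cosets, and it is its own annihilator.

\emph{Reduction to one filter.} Write $\est_g(x)=\sum_fE_g(f)\wh x_f$, where $E_g$ is a linear combination of the functions $f\mapsto e(\ip ft)$, $t\in X$. The hypothesis, applied to a single frequency, gives $\operatorname{Re}E_g(g)\ge1/2$ and $\sum_{g\in S}|E_g(f)|\le3/2$ for every $f$. Define
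\[
\Phi(f)=\frac1{|S|}\sum_{g\in S}E_g(f+g)=\sum_{t\in X}w_te(\ip ft).
\]
Then $|\sum_tw_t|=|\Phi(0)|\ge1/2$. Since $S\subseteq V$, the sum of $|\Phi|$ over any coset of $V$ is at most $3k/(2|S|)\le2K$. Consequently $\E_f|\Phi(f)|\le2K/k$. This gives $|w_t|\le2K/k$ and $\E_f|\Phi(f)|^2=\sum_t|w_t|^2\le4K^3/k$. Also, for every $t_0$,
\[
\Big|\sum_{t\in t_0+V}w_t\Big|=\Big|\frac1k\sum_{f\in V}\Phi(f)e(-\ip f{t_0})\Big|\le\frac{2K}k .
\]

\emph{A transversal with large energy.} The $k$ coset sums add up to a number of modulus at least $1/2$. So at least $k/(8K)$ of them have modulus at least $1/(4k)$. At most $k/(16K)$ cosets contain more than $16K^2$ points of $X$. We can thus choose $Y\subseteq X$, with at most one point in each coset, such that $k/(16K)\le|Y|\le k$ and $|w_t|\ge1/(64K^2k)$ on $Y$.

Let $\Psi(f)=\sum_{t\in Y}(w_t/|w_t|)e(\ip ft)$. With norms taken with respect to the uniform probability measure, H\"older's inequality gives
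\[
K^{-O(1)}\le\sum_{t\in Y}|w_t|=\E_f\Phi(f)\overline{\Psi(f)}\le\|\Phi\|_{L^1}^{1/2}\|\Phi\|_{L^2}^{1/2}\|\Psi\|_{L^4}\le K^{O(1)}k^{-3/4}\|\Psi\|_{L^4}.
\]
The number of solutions of $y_1+y_2=y_3+y_4$ in $Y$ is at least $\|\Psi\|_{L^4}^4\ge K^{-O(1)}k^3$.

\emph{The subgroup.} By the two quoted results, some coset of a subgroup $A$ with $|A|\le k$ contains $K^{-O(1)}k$ points of $Y$. These points are distinct modulo $V$, so $|A/(A\cap V)|\ge K^{-O(1)}k$. Doubling maps $A$ into $A\cap V$ and has kernel $A\cap V$. Hence $|A\cap V|\ge|A/(A\cap V)|$, and
\[
k\ge|A|\ge|A/(A\cap V)|^2\ge K^{-O(1)}k^2 .
\]
This proves $K\ge k^c$.
\end{proof}

\section{Open Problems and Future Directions}

The main remaining question is whether $\Z_4^d$ has explicit sample sets of size $k^{1+o(1)}\log^{O(1)}N$ with the $\ell_1/\ell_1$ guarantee. By Theorem~\ref{thm:barrier}, a proof would have to go beyond linear estimates with bounded leakage. Within that class, we do not know whether $\log3$ is the best exponent. It would also be valuable to bring the running time of Theorem~\ref{thm:fast} close to the number of samples. Finally, our sets are designed for the null space inequality, and the construction of partial Fourier RIP matrices with $k^{2-\Omega(1)}\log^{O(1)}N$ rows for all $k$ remains open.

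\end{document}
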